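\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Mu}{\mathsf{M}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\half}{\frac12}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[A Criterion for Smoothness of Density]{A Necessary and Sufficient Condition for Smoothness of Density for Equations Driven by Fractional Brownian Motion}
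\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider differential equations on a closed manifold, driven along linearly independent smooth vector fields by fractional Brownian motion with Hurst parameter $\frac14<H<\half$, and prove a necessary and sufficient condition for the solution to have a smooth density. The condition is a logarithmic estimate for a deterministic operator built from the vector fields. For area processes with a variable weight, it reduces to an explicit condition on the weight.
\end{abstract}
\maketitle

\section{Introduction}

Let $B=(B^1,\dots,B^d)$ be a fractional Brownian motion with Hurst parameter $\frac14<H<\half$, and let $V_0,\dots,V_d$ be smooth real vector fields on a closed Riemannian manifold $M$. Let $Y^x$ solve the rough differential equation
\begin{equation}\label{e.rde}
dY_t=V_0(Y_t)\,dt+\sum_{i=1}^dV_i(Y_t)\,dB^i_t,\qquad Y_0=x.
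\end{equation}
We say that \eqref{e.rde} \emph{has a smooth density} if for each $t>0$ there is $p_t\in C^\infty(M\times M)$ such that $Y^x_t$ has law $p_t(x,x')\,dx'$ for all $x$.

On $L^2(M)$, set $\Lambda:=(1-\Delta)^{1/2}$ and $A_i:=V_i+\half\dv V_i$. For a self-adjoint operator $K\ge0$, write $K[u]:=\|K^{1/2}u\|^2\in[0,\infty]$. Define $\LL$ as the smallest solution, in the sense of quadratic forms, of
\begin{equation}\label{e.L}
\LL=1+\sum_{i=1}^dA_i^*\,\LL^{1-2H}A_i.
\end{equation}
It is obtained by iterating the right-hand side, starting from $1$ (see Lemma~\ref{l.L}). At $H=\half$, \eqref{e.L} would give $1+L$, where $L:=\sum_iA_i^*A_i$ is the sub-Laplacian.

Our main result is the following.

\begin{theorem}\label{t.main}
Suppose that $V_1,\dots,V_d$ are linearly independent at every point. Then the following are equivalent.
\begin{enumerate}
\item[(a)] Equation \eqref{e.rde} with $V_0=0$ has a smooth density.
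\item[(b)] Equation \eqref{e.rde} has a smooth density for every smooth $V_0$.
\item[(c)] For each $\eps>0$ there is a constant $C_\eps$ such that
\[
(\log\Lambda)[u]\le\eps\,\LL[u]+C_\eps\|u\|^2\qquad(u\in L^2(M)).
\]
\end{enumerate}
If these statements hold for $H$, they hold for every Hurst parameter in $(\frac14,H)$.
\end{theorem}

Any equation satisfies the independence hypothesis once $B$ modulo $\mathbb Z^d$ is adjoined to the unknowns. The theorem therefore also decides, for arbitrary vector fields, when the driver and the solution have a smooth joint density. Independence is used only in Lemma~\ref{l.gauge}, and we do not know whether it can be removed from Theorem~\ref{t.main}.

Driscoll \cite{Dr} proved that planar fractional Brownian motion and its L\'evy area have a smooth joint density when $\frac13<H<\half$, and raised the prospect of a general theory. Under H\"ormander's bracket condition that theory now exists. Smoothness for $H>\half$ is due to Baudoin and Hairer \cite{BH}, and existence of a density in the rough case to Cass and Friz \cite{CF}. After the work of Hu and Tindel \cite{HT}, Hairer and Pillai \cite{HP}, and Cass, Litterer and Lyons \cite{CLL}, smoothness for all $H>\frac14$ was proved by Cass, Hairer, Litterer and Tindel \cite{CHLT}; their theorem also admits brackets with the drift, which we do not consider. Geng and Wang \cite{GW} obtained conditional densities, without smoothness, for degenerate line integrals.

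For Brownian motion the bracket condition is far from necessary; see Kusuoka and Stroock \cite{KS} and Bell and Mohammed \cite{BM}. In the corresponding analytic theory it is replaced by superlogarithmic estimates for $L$, as in Morimoto \cite{Mo} and Christ \cite{Ch}. These arguments rest on martingales or on the generator, and \eqref{e.rde} has neither. We know of no earlier necessary and sufficient condition for fractional noise. Our second result shows that $\LL$ can stand in for the missing generator. Let $J_t(x)$ be the Jacobian determinant of $x\mapsto Y^x_t$, and put
\[
S_tu(x):=\E\big[J_t(x)^{1/2}u(Y^x_t)\big].
\]
For divergence-free vector fields, $S_t$ is the transition operator.

\begin{theorem}\label{t.green}
Let $V_0=0$ and let $V_1,\dots,V_d$ be arbitrary. Then $S_t$ is self-adjoint, nonnegative and decreasing in $t$, and for all $z\ge1$,
\[
C^{-1}(z+\LL)^{-1}\le\int_0^\infty e^{-zt}S_t\,dt\le C(z+\LL)^{-1},
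\]
where $C$ depends only on $H$ and $d$.
\end{theorem}

For area processes, condition (c) can be made explicit. Let $M$ be a principal circle bundle over $\TT^2=\R^2/\mathbb Z^2$, with fibre variable $\vartheta\in\R/2\pi\mathbb Z$. Let $V_1,V_2$ be the horizontal lifts of the coordinate fields for a smooth connection, so that $[V_1,V_2]=b\,\partial_\vartheta$ with $b\in C^\infty(\TT^2)$. Locally $V_i=\partial_i+a_i\partial_\vartheta$ and $b=\partial_1a_2-\partial_2a_1$. When $V_0=0$, the solution thus consists of $B$ and its area weighted by $b$. A nonzero constant $b$ gives the process of \cite{Dr} modulo a lattice.

\begin{theorem}\label{t.area}
Let $\beta(r):=\min_{x}\max_{|x'-x|\le r}|b(x')|$. The weighted area process has a smooth density if and only if
\[
\lim_{r\to0}r^{1/H}\log\beta(r)=0.
\]
\end{theorem}

\begin{corollary}\label{c.ex}\mbox{}
\begin{enumerate}
\item If $b=\exp(-|x_1|^{-\alpha})$ near the circle $x_1=0$, and $b$ has no zeros off this circle, then the density is smooth if and only if $\alpha<1/H$.
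\item There is a smooth weight for which the density is smooth for every $H\in(\frac14,\half)$, while for Brownian motion the law of $Y^x_1$ fails to be absolutely continuous for some $x$.
\end{enumerate}
\end{corollary}

The second example also shows that no function of $L$ can replace $\LL$ in Theorem~\ref{t.main}; see Remark~\ref{r.L}. We obtain as well a fractional version of the theorem of Bell and Mohammed, with no independence hypothesis. Write $V_I$ for an iterated bracket of $V_1,\dots,V_d$ of length $|I|$.

\begin{theorem}\label{t.bm}
Let $\Sigma\subset M$ be a smooth closed hypersurface, possibly empty, at each point of which one of $V_1,\dots,V_d$ is transversal. Suppose that for some $l\ge1$, $c,C>0$ and $0<\alpha<1/H$,
\[
\sum_{|I|\le l}\langle V_I(x),v\rangle^2\ge c\exp\big(-C\dist(x,\Sigma)^{-\alpha}\big)|v|^2\qquad(x\notin\Sigma,\ v\in T_xM).
\]
Then \eqref{e.rde} has a smooth density for every $V_0$.
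\end{theorem}

By Corollary~\ref{c.ex}, the exponent $1/H$ cannot be improved.

We do not use the Malliavin covariance matrix. For $H<\half$, the noise is a limit of sums of independent stationary Ornstein--Uhlenbeck processes. The solution and these processes together form a Markov process whose semigroup, with the weight $J_t^{1/2}$, is \emph{symmetric}. We prove two things about its energy form.
\begin{enumerate}
\item[1.] The trace of the form on $L^2(M)$ is comparable with $\LL$ (Propositions~\ref{p.ext} and~\ref{p.trace}).
\item[2.] A lower bound for $\LL$ at high frequencies gives a lower bound for the whole form (Proposition~\ref{p.coer}).
\end{enumerate}
The first gives Theorem~\ref{t.green} and the necessity of (c); the second gives sufficiency.

Some of the ingredients have precedents. Ornstein--Uhlenbeck representations of fractional Brownian motion go back to Carmona and Coutin \cite{CC}, who drive all components by one Brownian motion. Reflection positivity of the noise for $H\le\half$ is studied in \cite{JNO}. Our energy form is that of a spin-boson Hamiltonian, and the construction in Proposition~\ref{p.ext} is in the spirit of interior boundary conditions \cite{LS,HLV}. Recursions resembling \eqref{e.L} occur in the resolvent method of \cite{LQSY}. Weights that vanish on a set with fine interior, as in Corollary~\ref{c.ex}(2), are familiar from magnetic Schr\"odinger operators \cite{CFu}.

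\section{Background}

Throughout,
\[
s:=\frac1{2H}\in(1,2),\qquad\theta:=1-2H\in(0,\tfrac12),\qquad\text{so that } s\theta=s-1.
\]
We write $\|u\|_{(k)}:=\|\Lambda^ku\|$ and $\Pi_N:=1_{(N,\infty)}(\Lambda)$. Constants $c,C>0$ may change from line to line.

\subsection{Rough Flows}

Fix $p\in(1/H,4)$ close to $1/H$. The process $B$ has a canonical lift to a geometric $p$-rough path \cite{CQ}. After embedding $M$ in a Euclidean space, we may use the following facts from \cite[Chapters 10 and 11]{FV}. The maps $\Phi_t:x\mapsto Y_t^x$ are smooth diffeomorphisms, which together with their derivatives depend continuously on the rough path. Over a time interval of length at most $1$ on which the rough path has $p$-variation at most $1$, the flow and its inverse are bounded in $C^k$ by a deterministic constant. By \cite{CLL}, $[0,t]$ can be cut into $\nu_t$ such intervals, where $\E e^{a\nu_t}<\infty$ for every $a$.

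For $\zeta\in\mathbb C$, put
\[
U_t(\zeta)u:=J_t^\zeta\cdot(u\circ\Phi_t),\qquad P_t(\zeta):=\E\,U_t(\zeta).
\]
Thus $P_t(0)$ is the transition operator, $P_t(\half)=S_t$, and $U_t(\zeta)$ is unitary when $\re\zeta=\half$. Multiplying over the $\nu_t$ intervals, and using duality when $k<0$, we obtain
\begin{equation}\label{e.mom}
\sup_{r\le t}\E\,\|U_r(\zeta)\|^2_{(k)\to(k)}<\infty\qquad(k\in\mathbb Z),
\end{equation}
locally uniformly in $\zeta$. In particular, $P_t(\zeta)$ is an entire function of $\zeta$.

If $V_0=0$, self-similarity identifies the flow at time $t\le1$, in law, with the flow at time $1$ along the fields $t^HV_i$. Each of the $\nu_1$ intervals then contributes at most $Ct^H$ to $\log J$, so
\begin{equation}\label{e.jac}
\sup_{0<t\le1}\E\exp\big(t^{-H}\|\log J_t\|_\infty\big)<\infty.
\end{equation}

\subsection{Quadratic Forms}

We use four standard facts about nonnegative self-adjoint operators. Here $0\le a\le1$.
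\begin{enumerate}
\item[(F1)] If $\|G\|\le c_0$ and $K'[Gu]\le c_1^2K[u]$ for all $u$, then $K'^a[Gu]\le c_0^{2-2a}c_1^{2a}K^a[u]$ \cite{Ka}. In particular, $K'\le K$ implies $K'^a\le K^a$.
\item[(F2)] If $\iota$ is an isometry and $K$ is bounded, then $\iota^*K^a\iota\le(\iota^*K\iota)^a$ \cite{Ha}.
\item[(F3)] If $K_j$ increases and $\sup_jK_j[u]$ is finite on a dense set, then this supremum is the form of a self-adjoint $K$, and $K_j\to K$ in the strong resolvent sense \cite{Si}. Writing $K^a$ as an integral of resolvents shows that $K_j^a[u]\uparrow K^a[u]$.
\item[(F4)] For $\mu>0$ and all $v,v'$, $\frac{K}{K+\mu}[v]\le\|v-v'\|^2+\mu^{-1}K[v']$.
\end{enumerate}

\subsection{The Operator $\LL$}

By a \emph{system} we mean a tuple $A=(A_1,\dots,A_d)$ with $A_i=V_i+\half\dv V_i+\ii c_i$, where the $c_i$ are smooth real functions. Each $A_i$ is skew-adjoint on $\{u:V_iu\in L^2\}$. Norms and forms of tuples are summed over components: $K[Au]:=\sum_iK[A_iu]$, with value $+\infty$ if $u$ is outside the domain of some $A_i$. Define closed forms by
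\[
K_0:=1,\qquad K_{j+1}[u]:=\|u\|^2+K_j^\theta[Au].
\]

\begin{lemma}\label{l.L}
For any system, $K_j$ increases to a self-adjoint operator $\LL$ such that $\LL[u]=\|u\|^2+\LL^\theta[Au]$. It has the following properties.
\begin{enumerate}
\item If $Q\ge1$, $a\ge1$ and $\|u\|^2+Q^\theta[Au]\le aQ[u]$ for all $u$, then $\LL\le a^sQ$. In particular, $\LL\le C\Lambda^{2s}$.
\item With $T:=\LL^{2H}$, one has $T^{a-1}[Au]\le d\,T^a[u]$ for $1\le a\le s$. In particular, $\|Au\|^2\le d\,\LL^{2H}[u]$.
\item If $z\ge0$ and $Q=z+\LL$, then
\[
Q^\theta[Au]\le\LL[u]+dz^\theta\LL^{2H}[u]\le(1+d)Q[u].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The sequence increases by (F1). Under the hypothesis of (1), $K_j\le a^sQ$ implies $K_{j+1}\le a^{s\theta+1}Q=a^sQ$. The hypothesis holds for $Q=\Lambda^{2s}$, because $\|A_iu\|_{(s-1)}\le C\|u\|_{(s)}$. Now (F3) gives the limit, the equation and (1).

For (2), the equation says that $T^{(s-1)/2}A_iT^{-s/2}$ is a contraction. Take unit vectors $u,v$ in a bounded spectral subspace of $T$, and consider
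\[
f(w):=\langle A_iT^{-w/2}u,\;T^{(\bar w-1)/2}v\rangle.
\]
This function is entire and bounded on vertical strips. We have $|f|\le1$ on $\re w=s$, and, by skew-adjointness, also on $\re w=1-s$. The three lines theorem gives $|f(a)|\le1$, and (2) follows by density and closedness.

For (3), use $Q^\theta\le\LL^\theta+z^\theta$, part (2), and $z^\theta\LL^{1-\theta}\le z+\LL$.
\end{proof}

\subsection{Reversible Approximation}

For $m\ge1$, let $\mathcal I_m$ be the set of dyadic intervals of length $2^{-m}$ contained in $(2^{-m},2^m]$. For $I\in\mathcal I_m$, set
\[
\omega_I:=c_H(\sup I)^{-s},\qquad c_H:=\big(2\Gamma(1-2H)\big)^{-s}.
\]
Let $X^I$ be independent stationary $\R^d$-valued solutions of
\[
dX^I=-\omega_IX^I\,dt+\sqrt{2\omega_I|I|}\,dZ^I,
\]
where the $Z^I$ are Brownian motions, and put $B^m_t:=\sum_I(X^I_0-X^I_t)$. Each component of $B^m$ has stationary increments, with variance function
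\[
2\sum_I|I|\,(1-e^{-\omega_It})\ \uparrow\ 2\int_0^\infty\big(1-e^{-c_Ht\sigma^{-s}}\big)\,d\sigma=t^{2H}.
\]
These functions are concave and increasing. Hence the two-dimensional $s$-variation of the covariance on $[r,t]^2$ is at most $C(t-r)^{2H}$, uniformly in $m$; see \cite[Theorem 10.9]{FH}, and compare the Appendix of \cite{Dr}. Since $s<2$, this bound and the convergence of covariances imply that the Stratonovich lifts of $B^m$ converge in law, as $p$-rough paths, to the lift of $B$ \cite[Chapter 15]{FV}.

Fix $\zeta$ with $\re\zeta=\half$, let $A_i=V_i+\zeta\dv V_i$, and let $U^m_t$ be the operator $U_t(\zeta)$ for the driver $B^m$. Then $U^m_tu\to U_t(\zeta)u$ in law in $L^2(M)$.

Let $\gamma_m$ be the law of $X_0=(X^I_0)_I$. On $L^2(\gamma_m;L^2(M))$, with Gaussian variables $\xi=(\xi_I)$, define
\begin{align*}
\mathcal T^m_t\Psi(\xi)&:=\E\big[U^m_t\Psi(X_t)\,\big|\,X_0=\xi\big],\\
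\EE_m(\Psi)&:=\sum_I\omega_I|I|\,\|(\partial_{\xi_I}-A)\Psi\|^2.
\end{align*}
The derivatives are taken in the sense of distributions. We identify $u\in L^2(M)$ with the function constant in $\xi$, and write $\E\Psi$ for the mean over Gaussian variables. Then
\begin{equation}\label{e.conv}
\E\,\mathcal T^m_tu\longrightarrow P_t(\zeta)u\qquad\text{in }L^2(M).
\end{equation}
Call $\Psi$ \emph{regular} if it is smooth in $(x,\xi)$ and each derivative is $O(e^{C|\xi|})$.

\begin{lemma}\label{l.gen}\mbox{}
\begin{enumerate}
\item If $V_0=0$, then $\mathcal T^m_t=e^{-t\HH_m}$, where $\HH_m\ge0$ is the self-adjoint operator with form $\EE_m$.
\item For any $V_0$ and any $u\in C^\infty(M)$, the function $\Psi_t:=\mathcal T^m_tu$ is regular, and $\frac{d}{dt}\|\Psi_t\|^2=-2\EE_m(\Psi_t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Markov property and unitarity show that $\mathcal T^m$ is a contraction semigroup. Put $\nabla_I:=\partial_{\xi_I}-A$, so that $\nabla_I^*=-\nabla_I+\xi_I/|I|$. We have
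\[
dU^m=U^m\Big(A_0\,dt+\sum_iA_i\circ dB^{m,i}\Big),\qquad A_0:=V_0+\zeta\dv V_0.
\]
By It\^o's formula, the generator on regular functions is therefore
\[
A_0+\sum_I\omega_I\big(|I|\,\nabla_I\cdot\nabla_I-\xi_I\cdot\nabla_I\big)=A_0-\sum_I\omega_I|I|\,\nabla_I^*\nabla_I.
\]
Chernoff's theorem \cite{Che} states that a symmetric first-order differential operator with bounded propagation speed on a complete manifold is essentially self-adjoint on $C_c^\infty$, as are its powers. Apply it to $\left(\begin{smallmatrix}0&\nabla^*\\ \nabla&0\end{smallmatrix}\right)$, where $\nabla=(\sqrt{\omega_I|I|}\,\nabla_I)_I$. It shows that $C_c^\infty$ is a core for both $\EE_m$ and $\HH_m$, which proves (1).

The derivatives of the flow solve linear It\^o equations with bounded diffusion coefficients and with drift coefficients of size $O(1+|X_t|)$. Hence $\Psi_t$ is regular and solves the backward equation. Since $A_0$ is skew-adjoint, (2) follows.
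\end{proof}

It is convenient to realize $\xi_I$ as the increment over $I$ of an auxiliary $d$-dimensional Brownian motion $(W_\sigma)_{\sigma\ge0}$. For $k\ge0$, put
\[
\ell_k:=2^{-k},\qquad w_k:=W_{2\ell_k}-W_{\ell_k}.
\]
We can change variables from $\xi$ to $w_0,\dots,w_m$ and further Gaussian variables independent of these. The partial derivative in $w_k$ is then
\[
\partial_k=\ell_k^{-1}\sum_{I\subset(\ell_k,2\ell_k]}|I|\,\partial_{\xi_I},
\]
and Jensen's inequality gives
\begin{equation}\label{e.dyadic}
\sum_{k=0}^m\ell_k^{1-s}\|(\partial_k-A)\Psi\|^2\le C\,\EE_m(\Psi).
\end{equation}

\section{Proof of Theorem \ref{t.green}}

In this section all constants depend only on $H$ and $d$. Propositions~\ref{p.ext} and~\ref{p.trace} hold for every system $A$.

\subsection{Extension from $M$}

\begin{proposition}\label{p.ext}
Let $z\ge1$, $m\ge1$ and $\LL[u]<\infty$. Then there is $\Psi\in L^2(\gamma_m;L^2(M))$ with $\E\Psi=u$ and
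\[
z\|\Psi-u\|^2+\EE_m(\Psi)\le C\big(\LL[u]+z^\theta\LL^{2H}[u]\big).
\]
\end{proposition}

\begin{proof}
Put $Q:=z+\LL$ and $\kappa:=1/(2+2d)$. Let $\chi_\sigma$ be the spectral projection of $Q$ onto $\{\sigma Q^{2H}\le\kappa\}$. Since $1<s<2$, the spectral theorem gives
\begin{align}
\int_0^\infty Q[\chi_\sigma v]\,d\sigma&=\kappa\,Q^\theta[v],\label{e.s1}\\
\int_0^\infty\sigma^{-s}\|(1-\chi_\sigma)v\|^2\,d\sigma&=C\,Q^\theta[v],\label{e.s2}\\
\int_0^\infty\sigma^{1-s}Q^{2H}[\chi_\sigma v]\,d\sigma&=C\,Q^\theta[v].\label{e.s3}
\end{align}
Set $\psi_0:=u$ and, for $\sigma_1<\dots<\sigma_n$,
\[
\psi_n^{i_1\dots i_n}(\sigma_1,\dots,\sigma_n):=\chi_{\sigma_1}A_{i_1}\chi_{\sigma_2}A_{i_2}\cdots\chi_{\sigma_n}A_{i_n}u.
\]
Below, integrals of these kernels run over the simplex and include summation over all indices. Let $G_n:=\int Q^\theta[A\psi_n]$. By \eqref{e.s1} and Lemma~\ref{l.L}(3),
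\[
\int Q[\psi_{n+1}]\le\kappa G_n,\qquad G_{n+1}\le(1+d)\kappa G_n=\tfrac12G_n.
\]
Let $\Psi'$ be the sum over $n$ of the iterated It\^o integrals of $\psi_n$ against $W$. Then $\E\Psi'=u$ and $z\|\Psi'-u\|^2\le CG_0$. The geometric decay also shows that $\Psi'$ has a Malliavin derivative $D_\sigma\Psi'$, and that $A\Psi'$ is square integrable.

The $n$-th kernel of $(D^i_\sigma-A_i)\Psi'$ is $\psi_{n+1}$, with $(\sigma,i)$ inserted in its place in the ordering, minus $A_i\psi_n$. We integrate its squared norm against $\sigma^{-s}d\sigma$.

If $\sigma<\sigma_1$, or if $n=0$, the kernel equals $-(1-\chi_\sigma)A_i\psi_n$. By \eqref{e.s2}, this region contributes at most $CG_n$.

If $\sigma>\sigma_1$, we estimate the two terms separately. By Lemma~\ref{l.L}(2) and \eqref{e.s3}, the term $A_i\psi_n$ contributes at most
\begin{equation}\label{e.cross}
C\int\sigma_1^{1-s}\|A\psi_n\|^2\le C\int\sigma_1^{1-s}Q^{2H}[\chi_{\sigma_1}A\psi_{n-1}]\le CG_{n-1}.
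\end{equation}
In the other term, $\sigma$ is one of the last $n$ arguments of $\psi_{n+1}$. After relabelling, it contributes at most $n\int\sigma_2^{-s}\|\psi_{n+1}\|^2$. Dropping $\chi_{\sigma_1}$ and integrating over $\sigma_1\in(0,\sigma_2)$ bounds this by $Cn$ times the first integral in \eqref{e.cross}. Summing over $n$, we find
\[
\int_0^\infty\sigma^{-s}\|(D_\sigma-A)\Psi'\|^2\,d\sigma\le CG_0.
\]

Finally, let $\Psi:=\E[\Psi'\,|\,\xi]$. Then $(\partial_{\xi_I}-A)\Psi$ is the conditional expectation of $|I|^{-1}\int_I(D_\sigma-A)\Psi'\,d\sigma$. Since $\omega_I\le c_H\sigma^{-s}$ on $I$, we get $\EE_m(\Psi)\le CG_0$. Lemma~\ref{l.L}(3) bounds $G_0$ as required.
\end{proof}

\subsection{Trace on $M$}

For a square integrable $L^2(M)$-valued function $\Xi$ of $(w_k)_{k\ge n}$, put
\[
\FF_{n,m}(\Xi):=\ell_n^{-s}\|\Xi\|^2+\sum_{k=n}^m\ell_k^{1-s}\|(\partial_k-A)\Xi\|^2,\qquad\FF_n:=\FF_{n,\infty}.
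\]
The operators $\partial_k-A$ are understood weakly, that is, coefficient by coefficient in the Hermite expansion. These forms are therefore weakly lower semicontinuous.

Let $\E_k$ denote integration over $w_n,\dots,w_{k-1}$, and define
\[
\Theta^i_k:=\E_{k+1}\big[\ell_k^{-1}w^i_k\,\Xi\big]\qquad(k\ge n).
\]

\begin{lemma}\label{l.key}
For each $i$, one has $\sum_{k\ge n}\ell_k\FF_n(\Theta^i_k)\le C\FF_n(\Xi)$.
\end{lemma}

\begin{proof}
Assume that $\FF_n(\Xi)<\infty$. Let $\PP_l$ project onto the Wiener chaoses of order at least $l$, and put
\[
\rho_k:=(\partial_k-A)\Xi,\qquad a_k:=\|\PP_2\E_k\Xi\|,\qquad e_k^2:=\sum_{j\ge k}\ell_j\|\rho_j\|^2.
\]
Summing a geometric series gives $\sum_k\ell_k^{-s}e_k^2\le C\FF_n(\Xi)$. Gaussian integration by parts in $w_k$ gives
\begin{align}
A_i\E_{k+1}\Xi&=\Theta^i_k-\E_{k+1}\rho^i_k,\label{e.ibp}\\
A_j\Theta^i_k&=\E_{k+1}\big[(\ell_k^{-2}w_k^iw_k^j-\ell_k^{-1}\delta_{ij})\,\Xi-\ell_k^{-1}w_k^i\rho_k^j\big].\nonumber
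\end{align}
The coefficient of $\Xi$ in the second line is a Hermite polynomial of degree two. Hence
\begin{equation}\label{e.Atheta}
\ell_k\|A\Theta^i_k\|\le C(a_k+e_k).
\end{equation}

We next prove that $a_k$ decays. For a function $F$ of $(w_j)_{j\ge k'}$, the Hermite expansion gives $\|\PP_{l+1}F\|^2\le\sum_{j\ge k'}\ell_j\|\PP_l\partial_jF\|^2$. Consequently,
\begin{equation}\label{e.poin}
\|\PP_{l+1}F\|\le(2\ell_{k'})^{1/2}\|\PP_lAF\|+\Big(\sum_{j\ge k'}\ell_j\|(\partial_j-A)F\|^2\Big)^{1/2}.
\end{equation}
Let $k'=k+q$, with $q\ge1$ to be chosen. Apply \eqref{e.poin} with $l=0$ to $F=\E_{k'}\Theta_k^i$. Since $\|(\partial_j-A)F\|\le\ell_k^{-1/2}\|\rho_j\|$ for $j\ge k'$, \eqref{e.Atheta} yields
\[
\|\PP_1\E_{k'}\Theta^i_k\|\le C\ell_{k'}^{1/2}\ell_k^{-1}(a_k+e_k)+\ell_k^{-1/2}e_k.
\]
Now apply \eqref{e.poin} with $l=1$ to $F=\E_{k'}\Xi$, and use \eqref{e.ibp}:
\[
a_{k+q}\le C\ell_{k'}^{1/2}\Big(\sum_i\|\PP_1\E_{k'}\Theta^i_k\|+\|\rho_k\|\Big)+e_k\le C_1(2^{-q}a_k+e_k).
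\]
Here $C_1$ does not depend on $q$. Because $s<2$, we can fix $q$ with $C_12^{-q(1-s/2)}\le\half$. Then
\[
\ell_{k+q}^{-s/2}a_{k+q}\le\tfrac12\ell_k^{-s/2}a_k+C\ell_k^{-s/2}e_k.
\]
Using $a_k\le\|\Xi\|$ for $n\le k<n+q$, we obtain $\sum_k\ell_k^{-s}a_k^2\le C\FF_n(\Xi)$. By \eqref{e.Atheta},
\begin{equation}\label{e.third}
\sum_k\ell_k^{2-s}\|A\Theta_k^i\|^2\le C\FF_n(\Xi).
\end{equation}

Since $\Theta_k^i$ does not depend on $w_n,\dots,w_k$,
\[
\FF_n(\Theta^i_k)\le\ell_n^{-s}\|\Theta^i_k\|^2+\sum_{j>k}\ell_j^{1-s}\big\|\E_{k+1}[\ell_k^{-1}w_k^i\rho_j]\big\|^2+C\ell_k^{1-s}\|A\Theta^i_k\|^2.
\]
Multiply by $\ell_k$ and sum over $k$. For any $F$, the functions $w_k^i\,\E_{k+1}[\ell_k^{-1}w^i_kF]$ are the projections of $F$ onto mutually orthogonal subspaces. Bessel's inequality therefore bounds the first two terms by $\FF_n(\Xi)$, and \eqref{e.third} bounds the third.
\end{proof}

\begin{proposition}\label{p.trace}
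For all $n\ge0$ and all $\Xi$, one has $\LL[\E\Xi]\le C\FF_n(\Xi)$.
\end{proposition}

\begin{proof}
We show by induction on $j$ that $K_j[\E\Xi]\le C_*\FF_n(\Xi)$ for all $\Xi$, where $C_*\ge1$ will be chosen below. This is clear for $j=0$. Put $\mu_k:=C_*\ell_k^{-s}$, so that $\mu_k^\theta=C_*^\theta\ell_k^{1-s}$. For $x\ge0$,
\[
x^\theta\le C\Big(\mu_n^\theta+\sum_{k\ge n}\mu_k^\theta\,\frac{x}{x+\mu_k}\Big).
\]
Let $u=\E\Xi$. By \eqref{e.ibp}, $\|A_iu-\E\Theta^i_k\|\le\|\rho_k\|$. In particular, $\ell_n^{1-s}\|A_iu\|^2\le2\FF_n(\Xi)$. Apply (F4) with $v=A_iu$ and $v'=\E\Theta_k^i$, then the induction hypothesis for $\Theta_k^i$, and then Lemma~\ref{l.key}:
\begin{align*}
K_j^\theta[A_iu]&\le CC_*^\theta\Big(\ell_n^{1-s}\|A_iu\|^2+\sum_k\ell_k^{1-s}\|\rho_k\|^2+\sum_k\ell_k\FF_n(\Theta_k^i)\Big)\\
&\le CC_*^\theta\,\FF_n(\Xi).
\end{align*}
Thus $K_{j+1}[u]\le(1+CC_*^\theta)\FF_n(\Xi)$, with $C$ independent of $C_*$ and $j$. As $\theta<1$, a large $C_*$ closes the induction.
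\end{proof}

\subsection{The Green Operator}

\begin{proof}[Proof of Theorem~\ref{t.green}]
By Lemma~\ref{l.gen} and \eqref{e.conv}, $S_t$ is the strong limit of the compressions of $e^{-t\HH_m}$ to $L^2(M)$. It is therefore self-adjoint, nonnegative and decreasing. If $G_z:=\int_0^\infty e^{-zt}S_t\,dt$, then
\[
G_z[f]=\lim_m\ \max_\Psi\big\{2\re\langle f,\E\Psi\rangle-z\|\Psi\|^2-\EE_m(\Psi)\big\}.
\]
Proposition~\ref{p.ext} gives $G_z[f]\ge2\re\langle f,u\rangle-C(z+\LL)[u]$ for every $u$. Optimizing over $u$ proves the lower bound.

For the upper bound, let $\Xi_m$ be the conditional expectation of the $m$-th maximizer given $w_0,\dots,w_m$. By \eqref{e.dyadic}, the maximum is at most
\[
2\re\langle f,\E\Xi_m\rangle-c\big(z\|\Xi_m\|^2+\FF_{0,m}(\Xi_m)\big).
\]
The maximum is nonnegative, so $\Xi_m$ is bounded. Let $\Xi$ be a weak limit point and put $u=\E\Xi$. Lower semicontinuity and Proposition~\ref{p.trace} give
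\[
G_z[f]\le2\re\langle f,u\rangle-c(z+\LL)[u]\le C(z+\LL)^{-1}[f].\qedhere
\]
\end{proof}

We record two further consequences, both for $V_0=0$ and $0<t\le1$. First, (F2) applied to $e^{-\HH_m}$ gives, in the limit,
\begin{equation}\label{e.hansen}
S_t\le(S_1)^t.
\end{equation}
Second, $\|(1-e^{-t\HH_m})u\|\le\|\Psi-u\|+(t\,\EE_m(\Psi))^{1/2}$ for every $\Psi$. Proposition~\ref{p.ext} with $z=1/t$ therefore gives
\begin{equation}\label{e.incr}
\|u-S_tu\|^2\le C\big(t\,\LL[u]+t^{2H}\LL^{2H}[u]\big).
\end{equation}

\section{Proof of Theorem \ref{t.main}}

For $y\in\R$ and $\eta\in\R^d$, let $\LL_{y,\eta}$ be the operator of Lemma~\ref{l.L} for the system
\[
A^{y,\eta}_i:=V_i+(\tfrac12+\ii y)\dv V_i-\ii\eta_i.
\]
Thus $\LL=\LL_{0,0}$. We use two auxiliary conditions.
\begin{enumerate}
\item[(W)] There are numbers $\eps_N$, tending to $0$ as $N\to\infty$, such that for all $u$,
\[
\|\Pi_Nu\|^2\le\eps_N\big(\|u\|^2+\LL[u]/\log N\big).
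\]
\item[(W$^*$)] The same holds with $\LL_{y,\eta}$ in place of $\LL$, uniformly for $|y|\le1$ and $|\eta|\le(\log N)^{2H}$.
\end{enumerate}
Clearly (b) implies (a), and (c) implies (W). We will show that (a) implies (W), that (W) implies (W$^*$), and that (W$^*$) implies both (b) and (c).

\subsection{Coercivity of the Energy}

Without coupling to the noise, the form $\EE_m$ would have a large spectral gap in the fast Gaussian variables. With coupling, these variables can follow a nonzero value $\ii\eta$ of $A$ at little cost. This is the reason for the shifts in (W$^*$).

\begin{proposition}\label{p.coer}
There are constants $\eps_0,\lambda_0,C$, depending only on $H$ and $d$, with the following property. Let $A=A^{y,0}$, let $\lambda\ge\lambda_0$, and let $\Pi$ be an orthogonal projection of finite rank on $L^2(M)$. Suppose that
\[
\|\Pi u\|^2\le\eps_0\big(\|u\|^2+\lambda^{-1}\LL_{y,\eta}[u]\big)\qquad(u\in L^2(M),\ |\eta|^2\le\lambda).
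\]
Then for all sufficiently large $m$ and all regular $\Psi$,
\[
\lambda\|\Psi\|^2\le C\big(\EE_m(\Psi)+\|\partial_0\Psi\|^2+\lambda\|(1-\Pi)\Psi\|^2\big).
\]
\end{proposition}

\begin{proof}
Choose $k$ with $\ell_k^{-s}\le\lambda<\ell_{k+1}^{-s}$. Put $n:=k+q$, where $q$ is the least integer with $2d\,2^{-q}\le1/16$. Write $A^\eta:=A-\ii\eta$, and let $\FF^\eta$ denote the forms $\FF$ for this system.

By Proposition~\ref{p.trace} and the hypothesis, $\|\Pi\E\Xi\|^2\le C\eps_0\lambda^{-1}\FF_n^\eta(\Xi)$ whenever $|\eta|^2\le\lambda$. We claim that for large $m$,
\begin{equation}\label{e.finite}
\|\Pi\E\Xi\|^2\le2C\eps_0\lambda^{-1}\FF^\eta_{n,m}(\Xi)\qquad(|\eta|^2\le\lambda).
\end{equation}
Otherwise there are $m_l\to\infty$, $\eta_l\to\eta$ and $\Xi_l$ that violate \eqref{e.finite}, with $\|\Pi\E\Xi_l\|=1$. The $\Xi_l$ are bounded. Since $\Pi$ has finite rank, a weak limit $\Xi$ satisfies $\|\Pi\E\Xi\|=1$. Lower semicontinuity then contradicts the inequality for $\FF_n^\eta$.

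Let $g$ be the density of $w_k$, and let $\hat\Psi_\eta$ be the unitary Fourier transform of $\sqrt g\,\Psi$ in the variable $w_k$. From now on, norms include integration in $\eta$. We have
\[
\sqrt g\,(\partial_k-A)\Psi=\Big(\partial_k-A+\frac{w_k}{2\ell_k}\Big)\sqrt g\,\Psi.
\]
Expanding the square and integrating by parts gives
\begin{equation}\label{e.meas}
\|A^\eta\hat\Psi_\eta\|^2\le\|(\partial_k-A)\Psi\|^2+\frac d{2\ell_k}\|\Psi\|^2.
\end{equation}
Set
\[
\Xi_\eta:=e^{-\ii\eta\cdot(w_n+\dots+w_m)}\hat\Psi_\eta,
\]
and let $u_\eta$ be its mean over $w_n,\dots,w_m$. The remaining Gaussian variables are treated as parameters. Then $\|\Xi\|=\|\Psi\|$, $\|(1-\Pi)\Xi\|=\|(1-\Pi)\Psi\|$, and
\[
\|(\partial_j-A^\eta)\Xi\|=\|(\partial_j-A)\Psi\|\qquad(n\le j\le m).
\]

We make three estimates, using \eqref{e.dyadic} in each. First, the Gaussian Poincar\'e inequality and \eqref{e.meas} give
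\begin{align*}
\|\Xi-u\|^2&\le4\ell_n\|A^\eta\Xi\|^2+2\sum_{j=n}^m\ell_j\|(\partial_j-A)\Psi\|^2\\
&\le\tfrac1{16}\|\Psi\|^2+C\lambda^{-1}\EE_m(\Psi).
\end{align*}
Second, integrating \eqref{e.finite} gives
\[
\|1_{|\eta|^2\le\lambda}\,\Pi u\|^2\le C\eps_0\big(\|\Psi\|^2+\lambda^{-1}\EE_m(\Psi)\big).
\]
Third, $\|\eta\hat\Psi\|\le\|A\Psi\|+\|A^\eta\hat\Psi\|$ and $\|A\Psi\|\le\|\partial_0\Psi\|+\|(\partial_0-A)\Psi\|$. Since $\ell_k^{-1}\le\lambda^{2H}$, \eqref{e.meas} gives
\[
\|1_{|\eta|^2>\lambda}\,\Xi\|^2\le C\lambda^{-1}\big(\EE_m(\Psi)+\|\partial_0\Psi\|^2\big)+C\lambda^{2H-1}\|\Psi\|^2.
\]
Insert these estimates in
\[
\|\Psi\|\le\|1_{|\eta|^2>\lambda}\Xi\|+\|(1-\Pi)\Xi\|+\|\Xi-u\|+\|1_{|\eta|^2\le\lambda}\Pi u\|.
\]
For small $\eps_0$ and large $\lambda_0$, the multiples of $\|\Psi\|$ on the right can be absorbed.
\end{proof}

The term $\|\partial_0\Psi\|^2$ is controlled along the evolution.

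\begin{lemma}\label{l.slow}
Let $u$ be smooth with $\|u\|=1$, and put $\Psi_r:=\mathcal T^m_ru$. For $r\le t$ and $\mu>0$,
\[
\|\partial_0\Psi_r\|^2\le\mu\|\Psi_r\|^2+Ce^{-c\mu},
\]
where $c,C$ depend only on $H$, $d$ and $t$.
\end{lemma}

\begin{proof}
Increasing $w_0^i$ by $a$ increases $X_0^{I,i}$ by $a|I|$ for each $I\subset(1,2]$. This changes $B^m$ in the same way as adding the drift $-a\sqrt{\omega_I|I|/2}$ to $Z^{I,i}$. By the Cameron--Martin theorem, the effect on $\Psi_r$ is to insert a factor $\exp(aG-\half a^2\E G^2)$ in the expectation. Here $G$ is a centered Gaussian variable, independent of $X_0$, with $\E G^2\le Ct$. Differentiating in $a$ gives
\[
\|(\partial_0^i)^n\Psi_r\|^2\le n!\,(Ct)^n.
\]
Let $\pi_j$ be the squared norm of the Hermite component of $\Psi_r$ of degree $j$ in $w_0^i$. The last bound reads $\sum_j\binom jn\pi_j\le(Ct)^n$. Hence $\sum_j(1+\delta)^j\pi_j\le2$ for $\delta=1/(2Ct)$. Now split the sum $\|\partial_0^i\Psi_r\|^2=\sum_jj\pi_j$ at $j=\mu/d$.
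\end{proof}

\subsection{Sufficiency}

\begin{proposition}\label{p.suff}
For arbitrary vector fields, \emph{(W$^*$)} implies \emph{(b)} and \emph{(c)}.
\end{proposition}

\begin{proof}
Fix $V_0$, $t>0$ and an integer $q\ge1$. Let $\zeta=\half+\ii y$ with $|y|\le1$, and put
\[
\lambda:=q\log N,\qquad\Pi:=1_{(N,N^4]}(\Lambda),\qquad\Pi'_N:=1_{[N^2,N^3]}(\Lambda).
\]
Since $2H>\half$, we have $\lambda^{1/2}\le(\log N)^{2H}$ for large $N$. Thus (W$^*$) gives the hypothesis of Proposition~\ref{p.coer} for large $N$, uniformly in $y$.

Take a unit vector $u$ in the range of $\Pi'_N$, and let $\Psi_r=\mathcal T^m_ru$ with $m$ large. Combine Lemma~\ref{l.gen}, Proposition~\ref{p.coer}, and Lemma~\ref{l.slow} with $\mu$ a small multiple of $\lambda$. For $r\le t$, we obtain
\[
\frac d{dr}\|\Psi_r\|^2\le-c\lambda\|\Psi_r\|^2+Ce^{-c\lambda}+2\lambda\,\E\|(1-\Pi)U^m_ru\|^2,
\]
where $c,C$ depend only on $H$, $d$ and $t$. The last expectation is that of a bounded continuous function of the rough path. Integrating and letting $m\to\infty$, we find
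\[
\|P_t(\zeta)u\|^2\le Ce^{-c\lambda}+2\lambda\int_0^t\E\|(1-\Pi)U_r(\zeta)u\|^2\,dr.
\]
For each $k\ge1$,
\[
\|(1-\Pi)U_r(\zeta)u\|\le N^{k}\|U_r(\zeta)u\|_{(-k)}+N^{-4k}\|U_r(\zeta)u\|_{(k)}.
\]
Also $\|u\|_{(-k)}\le N^{-2k}$ and $\|u\|_{(k)}\le N^{3k}$. By \eqref{e.mom}, the integral above is $O(N^{-2k})$. As $q$ and $k$ are arbitrary, $\|P_t(\zeta)\Pi'_N\|$ decays faster than any power of $N$, uniformly for $|y|\le1$.

The functions $\zeta\mapsto P_t(\zeta)\Pi'_N$ are holomorphic and uniformly bounded on $|\zeta-\half|<2$. The two-constants theorem \cite[Theorem 4.3.7]{Ra}, applied in this disc slit along the segment just considered, gives the same decay at $\zeta=0$. Summing over frequency bands, we see that $P_t(\zeta)\Lambda^k$ is bounded for all $k$ when $\zeta\in\{0,\half\}$. Interpolation with \eqref{e.mom} shows that $\Lambda^kP_t(\zeta)\Lambda^k$ is bounded for all $k$.

Thus $P_t(0)$ has a smooth kernel. Since $x\mapsto\E f(Y^x_t)$ is continuous for continuous $f$, this kernel is the density of $Y^x_t$ for every $x$. This proves (b).

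For (c), take $V_0=0$. For each $k$ there is $a\ge0$ with $S_1\le e^a\Lambda^{-k}$. Put $z:=a+1$ and $K:=1+k\log\Lambda$. By \eqref{e.hansen} and (F1), $e^{-zt}S_t\le e^{-tK}$ for $t\le1$. For $t\ge1$ we have $S_t\le S_1$. Hence
\[
\int_0^\infty e^{-zt}S_t\,dt\le\int_0^1e^{-tK}dt+e^{-K}\le2K^{-1}.
\]
Theorem~\ref{t.green} now gives $k\log\Lambda\le2C(z+\LL)$, with $C$ independent of $k$. This is (c).
\end{proof}

To pass from (W) to (W$^*$), we remove the shift $\eta$ by local changes of gauge. For small $R$, there is a partition of unity $\{\chi_j\}$ on $M$ with the following properties. Each $\chi_j$ is supported in a geodesic ball $B(x_j,R)$, and its derivatives of order $l\le3$ are $O(R^{-l})$. The indices fall into a bounded number of \emph{classes}, within each of which the balls $B(x_j,2R)$ are disjoint.

\begin{lemma}\label{l.gauge}
If $V_1,\dots,V_d$ are linearly independent at every point, then \emph{(W)} implies \emph{(W$^*$)}.
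\end{lemma}

\begin{proof}
Put $z:=\log N$ and $R:=z^{-H}$, so that $z=R^{-2s}$ and the range of $\eta$ in (W$^*$) is $|\eta|\le R^{-2}$. Fix one class. Let $\chi$ be the sum of its functions $\chi_j$, and let $\mathcal B$ be the union of its balls $B(x_j,R)$.

By independence, there is a smooth real function $\phi$ on $M$, with $|\nabla\phi|\le C|\eta|$, which on each of these balls is linear in normal coordinates and satisfies $V_i\phi(x_j)=\eta_i$ for all $i$. For $f\in C_c^\infty(\mathcal B)$, put $\Mu_fu:=e^{-\ii\phi}fu$. Then
\[
A^{0,0}_i\Mu_f=\Mu_fA_i^{y,\eta}+\Mu_{f_i},\qquad f_i:=V_if+\ii(\eta_i-V_i\phi-y\dv V_i)f.
\]
On $\mathcal B$ we have $R^l|\nabla^l(\eta_i-V_i\phi)|\le CR|\eta|\le CR^{-1}$ for $l\le2$. Lemma~\ref{l.mult} of the Appendix therefore applies, and $v:=e^{-\ii\phi}\chi u$ satisfies
\[
(z+\LL)[v]\le C(z+\LL_{y,\eta})[u].
\]
Splitting $v$ at frequency $\sqrt N$ gives
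\[
\|\Pi_N\chi u\|=\|\Pi_Ne^{\ii\phi}v\|\le\|\Pi_{\sqrt N}v\|+CN^{-1}(\sqrt N+|\eta|)\|v\|.
\]
Apply (W) at $\sqrt N$ to $v$, and sum over the classes.
\end{proof}

\subsection{Necessity}

\begin{proposition}\label{p.nec}
For arbitrary vector fields, \emph{(a)} implies \emph{(W)}.
\end{proposition}

\begin{proof}
Let $V_0=0$ and write $P_t:=P_t(0)$. Lemma~\ref{l.anal} of the Appendix provides a half-disc $\Omega=\{|w|<w_*,\ \re w>0\}$ and a function $t(w)$ with $0<t(w)\le w$ for real $w\in\Omega$. The functions $f_N(w):=\Pi_NP_{t(w)}$ extend holomorphically to $\Omega$, and
\[
\|f_N(w)\|\le C|w|/\re w.
\]
The functions $h_N:=\log\|f_N\|/\log N$ are subharmonic and locally uniformly bounded above. By (a), they tend to $-\infty$ at each real point of $\Omega$. Bound $h_N$ by its Poisson integral over a half-disc whose diameter is a real segment in $\Omega$. Fatou's lemma then shows that $\sup_Dh_N=:-q_N\to-\infty$ for some fixed closed disc $D\subset\half\Omega$.

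For small $\tau>0$, the function $w\mapsto\frac{\tau}{w+\tau}f_N(w+\tau)$ is bounded by $C$ on $\half\Omega$. It is bounded by $N^{-q_N}$ on the disc $D'$ concentric with $D$ and of half its radius. By Hopf's lemma, the harmonic measure of $\partial D'$ in $\half\Omega\setminus D'$, seen from $\tau$, is at least $c\tau$. The two-constants theorem gives
\[
\|f_N(2\tau)\|\le CN^{-c\tau q_N}.
\]

Fix $\delta\in(0,1)$, and take $2\tau=\delta/\log N$ and $t=t(2\tau)$. Then $\|\Pi_NP_t\|\to0$ as $N\to\infty$. By \eqref{e.jac}, $\|P_t-S_t\|\le Ct^H\to0$. By \eqref{e.incr},
\[
\|u-S_tu\|^2\le C\delta^{2H}\big(\|u\|^2+\LL[u]/\log N\big).
\]
Since $\|\Pi_Nu\|\le\|\Pi_NP_tu\|+\|(P_t-S_t)u\|+\|u-S_tu\|$ and $\delta$ is arbitrary, (W) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
The equivalence follows from Proposition~\ref{p.nec}, Lemma~\ref{l.gauge} and Proposition~\ref{p.suff}. Now let $\frac14<H'<H$, let $\LL'$ be the operator for $H'$, and put $T':=(\LL')^{2H'}$. By Lemma~\ref{l.L}(2) for $H'$, the operator $Q=(T')^s$ satisfies $\|u\|^2+Q^\theta[Au]\le(1+d)Q[u]$. Lemma~\ref{l.L}(1) gives $\LL\le C(T')^s\le C\LL'$. So (c) for $H$ implies (c) for $H'$.
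\end{proof}

\section{Proofs of Theorems \ref{t.area} and \ref{t.bm}}

\subsection{Weighted Area Processes}

Smoothness of the density does not depend on the metric, so we take $V_1,V_2,\partial_\vartheta$ to be orthonormal. Then $A_i=V_i$ and $\Lambda^2=1+L-\partial_\vartheta^2$. The spaces $\mathfrak h_k:=\ker(\partial_\vartheta-\ii k)$, $k\in\mathbb Z$, reduce $A_i$, $\Lambda$ and $\LL$. For $v\in\mathfrak h_k$, the modulus $|v|$ is a function on $\TT^2$.

\begin{proof}[Proof of Theorem~\ref{t.area}]
\emph{Sufficiency.} We verify (W) on each $\mathfrak h_k$, uniformly in $k$. If $|k|\le\sqrt N$, then
\[
N^2\|\Pi_Nu\|^2\le\|\Lambda u\|^2\le2N\|u\|^2+2\LL[u],
\]
which suffices. Suppose that $|k|>\sqrt N$. Fix $\delta\in(0,1)$, and put $z:=\log N$, $R:=z^{-H}$ and $r:=\delta R$. By hypothesis, $\beta(r)\ge N^{-o(1)}$. Let $v\in\mathfrak h_k$ be supported over a disc of radius $R$, with $\LL[v]<\infty$.

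The semigroup $e^{-tL}$ preserves positivity and acts on functions of the base as the heat semigroup. Hence $|(1+L)^{-a}f|\le(1-\Delta_{\TT^2})^{-a}|f|$ for $f\in\mathfrak h_k$ and $a>0$. By Lemma~\ref{l.L}(2) and (F1), $(1+L)^{s-1}\le3\LL^\theta$. Sobolev's inequality, with $q:=2/(2-s)>2$, now gives
\begin{equation}\label{e.sob}
\big\|\nabla|v|\big\|_{L^q}\le C\|Av\|_{L^q}\le C\LL^\theta[Av]^{1/2}\le C\LL[v]^{1/2}.
\end{equation}

Tile $\TT^2$ by squares of side between $4r$ and $8r$. Since $b$ is Lipschitz, each square contains a disc of radius $\rho\ge N^{-o(1)}$ on which $|b|\ge\beta(r)/2$. If $\varphi$ is a cutoff adapted to this disc, then
\[
|k|\int|b|\,|\varphi v|^2=\big|\langle[V_1,V_2]\varphi v,\varphi v\rangle\big|\le\|A(\varphi v)\|^2\le C\rho^{-2}\LL[v].
\]
So for large $N$, the minimum of $|v|^2$ on each square is at most $N^{-1/3}\LL[v]$. Morrey's inequality on each square and \eqref{e.sob} give $\|v\|_{L^q}\le Cr\LL[v]^{1/2}$. By H\"older's inequality,
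\[
\|v\|^2\le CR^{2s-2}\|v\|_{L^q}^2\le C\delta^2z^{-1}\LL[v].
\]

Now take a partition of unity $\{\chi_j\}$ on $\TT^2$ at scale $R$. Apply Lemma~\ref{l.mult} to multiplication by $\sum_j\pm\chi_j$, summed over one class, and average over the signs. This gives $\sum_j\LL[\chi_ju]\le C(z+\LL)[u]$. Therefore, for $u\in\mathfrak h_k$,
\[
\|u\|^2\le C\sum_j\|\chi_ju\|^2\le C\delta^2\big(\|u\|^2+\LL[u]/z\big).
\]
As $C$ is independent of $\delta$, (W) holds.

\emph{Necessity.} Suppose that the limit condition fails. Then for some $\delta>0$ there are discs of arbitrarily small radius $r$ on which $|b|\le\exp(-3\delta r^{-1/H})$. Put $k:=\lceil\exp(\delta r^{-1/H})\rceil$. Interpolation with the $C^4$ norm of $b$ gives $|\nabla^lb|\le C/k$ on such a disc for $l\le2$. In the radial gauge, $V_i=\partial_i+a_i\partial_\vartheta$ over the disc, with $|\nabla^la_i|\le C/k$ for $l\le2$.

For $f$ supported in the disc, define $\Mu_f:L^2(\TT^2)\to L^2(M)$ by $\Mu_fv:=e^{\ii k\vartheta}fv$. Then
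\[
V_i\Mu_f=\Mu_f\partial_i+\Mu_{f_i},\qquad f_i:=\partial_if+\ii ka_if.
\]
Let $f=v$ be a fixed bump function rescaled to the disc, and put $u:=\Mu_fv$. Lemma~\ref{l.mult}, and Lemma~\ref{l.L}(1) for the system $(\partial_1,\partial_2)$, give
\[
\LL[u]\le C\big(r^{-2s}\|v\|^2+\|v\|^2_{(s)}\big)\le Cr^{-1/H}\|u\|^2.
\]
On the other hand, $(\log\Lambda)[u]\ge\delta r^{-1/H}\|u\|^2$. Letting $r\to0$ contradicts (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.ex}]
In (1), $\beta(r)=\exp(-r^{-\alpha})$ for small $r$, and the claim follows.

For (2), take the trivial bundle with $V_1=\partial_1$ and $V_2=\partial_2+a\,\partial_\vartheta$, so that $b=\partial_1a$. Let $\varphi$ be a smooth function supported in the unit disc, with $\partial_1\varphi(0)=1$. Put $\rho_n:=\exp(-n^24^n)$ and
\[
a(x):=\sum_{n\ge n_0}\ \sum_{x'\in2^{-n}\mathbb Z^2/\mathbb Z^2}\pm\rho_n^{n+1}\,\varphi\Big(\frac{x-x'}{\rho_n}\Big).
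\]
The series converges in $C^\infty$. Choose the signs successively, so that at each centre $x'$ of generation $n$ the new contribution to $b(x')$ has the same sign as the sum of the earlier ones. For large $n_0$, later generations change $b(x')$ by at most $\rho_n^n/2$. Hence $\beta(2^{-n})\ge\half\exp(-n^34^n)$. Since $1/H>2$, Theorem~\ref{t.area} gives a smooth density.

Brownian motion on $\TT^2$, started uniformly, hits a given disc of radius $\rho$ before time $1$ with probability at most $C/\log(1/\rho)$. The sum of these bounds over all our discs is $C\sum_{n\ge n_0}n^{-2}$, which is less than $1$ for large $n_0$. With positive probability the path therefore avoids all the discs. On that event $a$ and $\nabla a$ vanish along the path, so $\vartheta$ is constant. For some starting point, the law of $\vartheta_1$ thus has an atom.
\end{proof}

\begin{remark}\label{r.L}
In the last example, the atom and Wiener's theorem show that $\langle e^{-L/2}e^{\ii k\vartheta},e^{\ii k\vartheta}\rangle$ does not tend to $0$ as $k\to\infty$. Hence $L$ has an infinite-dimensional bounded spectral subspace. Condition \emph{(c)} therefore fails if $\LL$ is replaced by any locally bounded function of $L$, although the density is smooth.
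\end{remark}

\subsection{Degeneracy on a Hypersurface}

\begin{proof}[Proof of Theorem~\ref{t.bm}]
By Proposition~\ref{p.suff}, it is enough to verify (W$^*$). Put $\|u\|_V:=\|u\|+\sum_{i=1}^d\|V_iu\|$. We recall Kohn's estimate \cite{Ko}, which needs no spanning hypothesis:
\[
\|V_Iu\|_{(\delta-1)}\le C\|u\|_V\qquad(|I|\le l,\ \delta=2^{1-l}).
\]
Indeed, suppose that $\|Xu\|_{(\delta'-1)}\le C\|u\|_V$ for a vector field $X$ and some $\delta'\le1$. Put $G:=\Lambda^{\delta'-2}[V_i,X]$, an operator of order $\delta'-1$. Then
\[
\|[V_i,X]u\|_{(\delta'/2-1)}^2=\langle Xu,V_i^*Gu\rangle-\langle V_iu,X^*Gu\rangle.
\]
Commuting $G$ past $V_i^*$ and $X^*$ bounds both terms by $C\|u\|_V^2$, and induction gives the estimate.

Let $g:=\det\big(\sum_{|I|\le l}V_I\otimes V_I\big)$. By Cramer's rule, for every smooth vector field $X$ the field $gX$ is a combination of the $V_I$ with smooth coefficients. Hence $\|gu\|_{(\delta)}\le C\|u\|_V$. By Friedrichs' lemma this holds whenever the right side is finite.

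Put $\gamma:=N^{-\delta/4}$. Let $0\le\varphi\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Write
\[
u=\varphi(g/\gamma)u+f\,gu,\qquad f:=\frac{1-\varphi(g/\gamma)}{g}.
\]
Let $A=A^{y,\eta}$ be as in (W$^*$). Since $\|f\|_{C^1}\le C\gamma^{-2}$,
\[
\|\Pi_N(fgu)\|\le CN^{-\delta/2}\|u\|_V\le CN^{-\delta/2}(\log N)\big(\|u\|+\|Au\|\big).
\]
By hypothesis, $\varphi(g/\gamma)$ is supported within distance $r:=C(\log N)^{-1/\alpha}$ of $\Sigma$. The imaginary terms of $A_i$ do not contribute to $V_i|u|^2$, so
\[
\big|V_i|u|^2\big|\le2|u|\,|A_iu|+C|u|^2.
\]
Integrating along flow lines transversal to $\Sigma$ gives
\[
\|\varphi(g/\gamma)u\|^2\le Cr\big(\|u\|^2+\|u\|\,\|Au\|\big).
\]
Finally, Lemma~\ref{l.L}(2) gives
\[
\|Au\|^2\le d(\log N)^{2H}\big(\|u\|^2+\LL_{y,\eta}[u]/\log N\big).
\]
Since $\alpha<1/H$, we have $r(\log N)^H\to0$, and (W$^*$) follows.
\end{proof}

\section{Appendix}

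\subsection{Multipliers}

Let $\mathcal B$ be a finite disjoint union of open Euclidean balls of radius $R\le1$. Geodesic balls are identified with Euclidean ones through normal coordinates. For $f\in C_c^\infty(\mathcal B)$, put
\[
|f|_j:=\max_{l\le j}R^l\|\nabla^lf\|_\infty.
\]
Let $A$ and $A'$ be two systems, possibly on different manifolds $M$ and $M'$, with operators $\LL$ and $\LL'$.

\begin{lemma}\label{l.mult}
Let $f\mapsto\Mu_f$ be a linear map from $C_c^\infty(\mathcal B)$ to the bounded operators $L^2(M)\to L^2(M')$, with $\|\Mu_f\|\le a|f|_0$. Suppose that, on the domain of $A_i$,
\[
A_i'\Mu_f=\Mu_fA_i+\Mu_{f_i},\qquad\text{where }|f_i|_2\le aR^{-1}|f|_3.
\]
Then, with $z:=R^{-2s}$,
\[
(z+\LL')[\Mu_fu]\le C|f|_3^2\,(z+\LL)[u].
\]
The constant depends only on $a$, $H$, $d$ and the dimension of the balls.
\end{lemma}

\begin{proof}
Put $Q:=z+\LL$, and let $K'_j$ be the iterates that define $\LL'$. Let $\kappa_j$ be the best constant such that $K'_j[\Mu_fu]\le\kappa_j|f|_3^2Q[u]$ for all $f$ and $u$. Then $\kappa_0\le a^2$. By (F1),
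\[
(K'_j)^\theta[\Mu_gv]\le C\kappa_j^\theta\,|g|_3^{2\theta}\,|g|_0^{2-2\theta}\,Q^\theta[v].
\]
Every $g\in C_c^\infty(\mathcal B)$ can be written as $\sum_{l\ge1}g_l$, with $g_l\in C_c^\infty(\mathcal B)$ and
\[
|g_l|_0\le C2^{-l}|g|_2,\qquad|g_l|_3\le C2^l|g|_2.
\]
To see this, contract $g$ towards the centre of each ball by the factor $1-2^{-l}$, mollify at scale $2^{-l}R$, and take successive differences. Since $\theta<\half$, we may sum over $l$ and obtain
\[
(K_j')^\theta[\Mu_gv]\le C\kappa_j^\theta|g|_2^2\,Q^\theta[v].
\]
Apply this to both terms of $A_i'\Mu_fu$. By Lemma~\ref{l.L}(3) and the inequality $R^{-2}Q^\theta=z^{1-\theta}Q^\theta\le Q$, we get $\kappa_{j+1}\le C(1+\kappa_j^\theta)$. Hence $\kappa_j$ is bounded, and we may let $j\to\infty$. The term $z\|\Mu_fu\|^2$ is at most $a^2|f|_0^2Q[u]$.
\end{proof}

\subsection{Continuation in Time}

When the vector fields are not divergence free, the transition operator is not symmetric. It nevertheless extends to a complex domain tangent to the right half-plane at the origin.

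\begin{lemma}\label{l.anal}
Let $V_0=0$. There are $a,w_*,C>0$ with the following property. With $t(w):=w-aw^{1+H}$, the function $w\mapsto P_{t(w)}(0)$ is defined on $(0,w_*)$ and extends holomorphically to $\{|w|<w_*,\ \re w>0\}$, with norm at most $C|w|/\re w$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l.gen}, \eqref{e.conv} and Vitali's theorem, for each real $y$ the function $t\mapsto P_t(\half+\ii y)$ extends holomorphically to $\re t>0$, with norm at most $1$.

Choose $\varphi\in C_c^\infty(-1,1)$ with $\sum_{n\in\mathbb Z}\varphi(\cdot-n)=1$. For fixed $r\in(0,1]$, write
\[
g_n(x):=e^{-x/2}\varphi(r^{-H}x-n)=\int\hat g_n(y)e^{\ii yx}\,dy.
\]
Then $\|\hat g_n\|_{L^1}\le Ce^{|n|r^H/2}$. For real $t$, we have $P_t(0)=\sum_nP_{t,n}$, where
\[
P_{t,n}:=\E\big[g_n(\log J_t)\,U_t(\tfrac12)\big]=\int\hat g_n(y)\,P_t(\tfrac12+\ii y)\,dy.
\]
Thus $P_{t,n}$ is holomorphic on $\re t>0$, with norm at most $Ce^{|n|r^H/2}$. For $0<t\le r$, \eqref{e.jac} improves this bound by a factor $Ce^{-|n|}$.

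Consider either of the two quadrants of the right half-plane. The harmonic measure of $(0,r)$, seen from a point $t$ with $|t|\le r/2$, is at least $\re t/(3|t|)$; this is checked by squaring $t$. By the two-constants theorem,
\[
\|P_{t,n}\|\le C\exp\Big(|n|\Big(\frac{r^H}2-\frac{\re t}{3|t|}\Big)\Big).
\]
The series therefore converges on the sector $\{|t|<r/2,\ \re t>3r^H|t|\}$, and its sum is bounded by $C|t|/\re t$. The extensions for different $r$ agree, since they agree for real $t$. Taking $r=3|t|$, we obtain an extension with the same bound on
\[
\mathcal D:=\{|t|<\tfrac13,\ \re t>6|t|^{1+H}\}.
\]

For $|\psi|\le\pi/2$ we have $\cos((1+H)\psi)\le C\cos\psi-c$. Hence, when $\re w>0$ and $a|w|^H$ is small,
\[
\re t(w)\ge\tfrac12\re w+ca|w|^{1+H},\qquad|t(w)|\le2|w|.
\]
Choose $a$ large and then $w_*$ small. Then $t(w)\in\mathcal D$ on the half-disc, and the claim follows.
\end{proof}

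\end{document}
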